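\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\pa{\partial}\def\e{\varepsilon}\def\al{\alpha}
\def\la{\langle}\def\ra{\rangle}
\def\cL{\mathcal L}\def\cE{\mathcal E}\def\cD{\mathcal D}\def\cH{\mathcal H}\def\cQ{\mathcal Q}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fp{\mathfrak p}\def\fe{\mathfrak e}
\def\diag{\operatorname{diag}}

\begin{document}

\title{Stable self-similar blowup for the cubic NLS in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the monotone self-similar blowup solution of $i\pa_tu+\Delta u+|u|^2u=0$ on $\RR^3$ is mode stable, and that it is asymptotically stable in $\dot H^1$ with no symmetry assumption. In particular, an open set of data in $H^1(\RR^3)$ undergoes the weak collapse predicted by Zakharov. The problem has no small parameter. The proof uses a Lyapunov functional carried by the velocity field of the profile, together with a double commutation in the first spherical class and the linearized energy law in the radial class. Its quantitative inputs are the enclosure of the two profile parameters by Dahne and Figueras, and finitely many computations with cosine polynomials printed in the paper.
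\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting and background}
We study
\begin{equation}\tag{NLS}\label{NLS}
i\pa_tu+\Delta u+|u|^2u=0,\qquad u|_{t=0}=u_0,\qquad x\in\RR^3 .
\end{equation}
The critical regularity is $s_c=\frac12$, midway between mass and energy. For $\nu\in\RR$, the substitution
\[
u(t,x)=\lambda^{-1-i\nu}v(\tau,y),\qquad \lambda=\sqrt{2(T-t)}=e^{-\tau},\qquad y=x/\lambda
\]
gives
\begin{equation}\label{renorm}
i\pa_\tau v+\Delta v-\nu v+i(1+y\cdot\nabla)v+|v|^2v=0 .
\end{equation}
Stationary solutions of \eqref{renorm} are called self-similar profiles.

\medskip\noindent\textit{Weak collapse.}
Zakharov proposed that solutions of \eqref{NLS} collapse along such a profile, without concentrating mass; see \cite{Z,ZK,SS}. Radial \cite{MPSS} and nonradial \cite{LPSSW} simulations select one profile, with decreasing modulus and $1/\nu\approx0.917$. Its existence was proved with computer assistance by Donninger--Sch\"orkhuber \cite{DS} and, independently, by Dahne--Figueras \cite{DF}. We use the second result.

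\begin{proposition}[{\cite[Section 3, Case II, $j=1$]{DF}}]\label{DF}
There are $\kappa\in[0.917356105,\,0.917356181]$ and a smooth radial solution $P$ of
$\Delta P-P+i\kappa(1+y\cdot\nabla)P+|P|^2P=0$ on $\RR^3$ with the following properties: $P(0)\in[1.8856569,\,1.8856571]$, $|P|$ is decreasing, and $P$ is asymptotic to a nonzero multiple of $|y|^{-1-i/\kappa}$ at infinity.
\end{proposition}

From now on $\nu=1/\kappa=1.090089\ldots$ and $Q(y)=\kappa^{-1/2}P(y/\sqrt\kappa)$. This is a stationary solution of \eqref{renorm}. Linearizing at $Q$ gives $\pa_\tau\e=\cL\e$, with the real-linear operator
\[
\cL\e=i\Delta\e-(1+i\nu+y\cdot\nabla)\e+i\big(2|Q|^2\e+Q^2\bar\e\big).
\]

\noindent\textit{Known stability results.}
For the power nonlinearity with $0<s_c\ll1$, Merle--Rapha\"el--Szeftel \cite{MRS} found an open set of data blowing up at the self-similar rate, and Bahri--Martel--Rapha\"el \cite{BMR} constructed exact profiles. Li \cite{LiI,LiII} proved their mode stability and asymptotic stability in dimensions up to ten. All these works perturb the mass-critical ground state. For $0<s_c<1$, Li \cite{Li0} proved stability up to a finite, unspecified codimension.

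For \eqref{NLS} itself, solutions blowing up on a circle \cite{HR,Zw} or on a contracting sphere \cite{MRS2,HPR} have been constructed within symmetry classes. The stability of $Q$ is part of \cite[Conjecture 1.1]{DF}. We also mention the recent self-similar solutions of defocusing energy-supercritical equations \cite{BCGS,OAI}; the one in \cite{OAI}, in dimension twelve, is stable.

\subsection{Main results}

\begin{theorem}[Mode stability]\label{thm1}
The spectrum of the complexification of $\cL$ on $\dot H^1(\RR^3)$ meets $\{\Re z\ge0\}$ exactly in $\{0,1,2\}$. The generalized eigenspaces are spanned respectively by
\begin{equation}\label{modes}
iQ;\qquad \pa_1Q,\ \pa_2Q,\ \pa_3Q;\qquad (1+i\nu+y\cdot\nabla)Q .
\end{equation}
On a closed invariant complement of these five modes, $\|e^{\tau\cL}\|\lesssim e^{-\omega\tau}$ for some $\omega>0$.
\end{theorem}

\begin{theorem}[Asymptotic stability]\label{thm2}
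There are $\epsilon_0,\omega>0$ such that the following holds. Let $u_0\in\dot H^1(\RR^3)$ satisfy $\epsilon:=\|u_0-Q\|_{\dot H^1}<\epsilon_0$. Then the solution of \eqref{NLS} blows up at a finite time $T$, and
\[
u(t,x)=\frac{e^{i\gamma_0}}{\lambda(t)^{1+i\nu}}\,\big(Q+\e(t)\big)\Big(\frac{x-x_0}{\lambda(t)}\Big),\qquad
\lambda(t)=\sqrt{2(T-t)},\qquad \|\e(t)\|_{\dot H^1}\lesssim\epsilon\,\lambda(t)^\omega ,
\]
with constants satisfying $|T-\frac12|+|x_0|+|\gamma_0|\lesssim\epsilon$.

The data of finite mass in this ball form a nonempty open subset of $H^1(\RR^3)$. For them $u(t)$ converges strongly in $L^2$ as $t\to T$, while $(2(T-t))^{1/4}\|\nabla u(t)\|_{L^2}\to\|\nabla Q\|_{L^2}$.
\end{theorem}

\noindent\textit{Comments on Theorems \ref{thm1} and \ref{thm2}.}

\smallskip\noindent\textit{1. Scope.}
The modes \eqref{modes} come from phase rotation, translation, and a shift of the blowup time. To our knowledge, Theorem \ref{thm2} is the first description of the blowup of \eqref{NLS} on an open subset of $H^1(\RR^3)$. We do not compute $\omega$, and we do not show that this regime is generic among all blowup solutions.

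\smallskip\noindent\textit{2. Origin of the methods.}
Energy--virial functionals go back, in this context, to Merle--Rapha\"el \cite{MR}, and Li \cite{LiII} used them to exclude eigenvalues. We write them in Madelung variables and in a frame moving with the profile. This makes the potential terms small enough at $s_c=\frac12$.

Removing symmetry modes before applying a virial identity is an idea of Martel \cite{Ma}. Li--Zhou \cite{LZ} removed the translation mode of a self-similar Keller--Segel solution by a wave operator. Our transformation is a matrix form of the classical double commutation \cite{GT}. The use of an explicit approximate profile follows Costin--Huang--Schlag \cite{CHS}. The passage from mode stability to nonlinear stability is in the spirit of \cite{Li0}; we include a short argument in $\dot H^1$.

\smallskip\noindent\textit{3. The numerical statements.}
Proposition \ref{DF} is computer-assisted. Apart from it, the numerical statements in this paper concern explicit cosine polynomials $F=\sum F_n\cos n\al$ and two symmetric matrices, of sizes $12$ and $5$. All defining data are printed, as exact decimals. The statements can be checked in finitely many steps, using $|F|\le\sum|F_n|$, sampling together with $|F_{\al\al}|\le\sum n^2|F_n|$, and Gaussian elimination. This arithmetic was done by hand with guard digits and cross-checked (see Remark \ref{check}). It has not been run through interval-arithmetic software.

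\subsection{Outline of proof}\mbox{}

\smallskip\noindent\textbf{Step 0. Reduction to finite dimensions.}
By local smoothing, the non-decaying solutions of the linearized equation are governed by a finite-dimensional space $X_u$. It splits into spherical classes $l\ge0$ (Section \ref{sec2}).

\smallskip\noindent\textbf{Step 1. A Lyapunov identity.}
We find quadratic forms with $\frac d{d\tau}\cE=-\cD$ (Section \ref{sec3}). If $\cD>0$, the number of non-decaying modes is at most the negative index of $\cE$.

\smallskip\noindent\textbf{Step 2. Nonradial classes.}
For $l\ge2$, both $\cE$ and $\cD$ have positive densities (Section \ref{sec4}). For $l=1$ we commute out the translation and Galilean modes. The new system has the centrifugal barrier of $l=3$, and its densities are again positive (Section \ref{sec5}).

\smallskip\noindent\textbf{Step 3. The radial class.}
The linearized energy vanishes on $X_u$. Under this constraint, and modulo the phase, $\cD$ is positive and $\cE$ has index at most one (Section \ref{sec6}).

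\subsection{Notations}
We put $r=|y|=2\tan(\al/2)$ with $0\le\al\le\pi$, and
\[
s=\frac{r^2}{4+r^2}=\frac{1-\cos\al}2,\qquad \eta=1-s,\qquad F'=\pa_rF,\qquad \dot F=r\pa_rF=\sin\al\,\pa_\al F .
\]
A dot never denotes a time derivative. Note that $\dot s=2s\eta$ and $r^2\eta^2=4s\eta=\sin^2\al$. On $\RR^2$ we use $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $z\wedge\tilde z=z\cdot J\tilde z$. Integrals in $\al$ are over $[0,\pi]$, and
\[
I_1=[0,\tfrac{5\pi}{12}],\qquad I_2=[\tfrac{5\pi}{12},\tfrac{3\pi}4],\qquad I_3=[\tfrac{3\pi}4,\pi].
\]

\part{Preparation}

\section{The profile and its linearization}\label{sec2}

\subsection{The profile}
The function $q=rQ$ solves $q''+irq'-\nu q+r^{-2}|q|^2q=0$.

\begin{lemma}\label{symbol}
For every $n$, $(r\pa_r)^nq$ is bounded. Thus $|\nabla^nQ|\lesssim_n(1+r)^{-1-n}$.
\end{lemma}
\begin{proof}
The function $p=q'+i\nu q/r$ satisfies
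\[
p'+i(r-\nu/r)p=r^{-2}(\nu^2-i\nu-|q|^2)q .
\]
Hence $p=c\,r^{i\nu}e^{-ir^2/2}+O(r^{-1})$. If $c\ne0$, then $(|q|^2)'=2\Re(\bar qp)$ oscillates with amplitude bounded below, which contradicts the monotonicity of $|q|/r$. So $c=0$, $p$ is given by the Duhamel integral from infinity, and $\dot q$ is bounded.

Suppose that $(r\pa_r)^kq$ is bounded for $k\le n$. Integrating by parts $n$ times against $e^{ir^2/2}$ in the Duhamel integral bounds $(r\pa_r)^n(rp)$, and hence $(r\pa_r)^{n+1}q$.
\end{proof}

Since $|Q|$ is decreasing and nonzero at large $r$, it never vanishes. Define real functions $M,m,j,\theta,U$ by
\[
M=|q|^2=4sm,\qquad \zeta=\dot q/q=j-i\theta,\qquad U=1-2\theta/r^2 .
\]
The equation for $q$ becomes
\begin{equation}\label{ric}
\dot\zeta+\zeta^2-\zeta+ir^2\zeta-\nu r^2+M=0,\qquad \dot M=2jM .
\end{equation}
Its imaginary part is the continuity equation for the velocity field $rU\pa_r$:
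\begin{equation}\label{cont}
(MrU)'=M,\qquad\text{equivalently}\qquad (rU)'=1-2jU,\quad\text{or}\quad (M\theta/r)'=Mj .
\end{equation}

Let $Y$ and $m_0$ be the cosine polynomials with the following coefficients, in units of $10^{-6}$:
\[\footnotesize\setlength{\arraycolsep}{3.5pt}
\begin{array}{c|rrrrrrrrrrrrr}
n&0&1&2&3&4&5&6&7&8&9&10&11&12\\\hline
\Re Y&2020743&709146&-38063&14000&10803&-2345&165&212&-91&23&-2&-2&1\\
\Im Y&603710&-349991&-38372&33556&-4901&-1494&934&-212&0&21&-10&3&0\\
m_0&1660028&1557547&505262&121024&25490&5400&1038&197&40&6&2&0&0
\end{array}
\]
Put
\[
Z=1+i\nu+\eta Y,\qquad \zeta_*=1-sZ,\qquad m_*=Q(0)^2\exp\Big(-\int_0^s\Re Y\,ds\Big).
\]
Define $M_*,j_*,\theta_*,U_*$ from $\zeta_*$ and $m_*$ as above. Then $\dot M_*=2j_*M_*$, and $j_*,\theta_*,U_*$ are cosine polynomials.

\begin{proposition}[Approximation of the profile]\label{approx}
We have $|m_*-m_0|\le10^{-5}$. Moreover:
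\begin{align*}
r\le4:&\quad |\zeta-\zeta_*|\le\frac{r^2}{32000},& |\dot\zeta-\dot\zeta_*|&\le\frac{r^2(5+r^2)}{36000},& \Big|\log\frac m{m_*}\Big|&\le\frac{r^2}{32000};\\
r\ge4:&\quad |\zeta-\zeta_*|\le\frac{0.008}{r^2},& |\dot\zeta-\dot\zeta_*|&\le0.004,& \Big|\log\frac m{m_*}\Big|&\le0.0012 .
\end{align*}
\end{proposition}

The proof is in Appendix \ref{appA}. In particular $|U-U_*|\le7\cdot10^{-5}$, $0.507\le m\le3.9$, $M\le2.37$, $1-j\sim s$, and $\nu-\theta=O(r^{-2})$ at infinity.

\subsection{Linearization around the profile}

\begin{lemma}\label{split}
The operator $\cL$ generates a strongly continuous semigroup on $\dot H^1$ which preserves the Schwartz class. There is an invariant splitting $\dot H^1=X_u\oplus X_s$ with the following properties: $\dim X_u<\infty$, the spectrum of $\cL|_{X_u}$ lies in $\{\Re z\ge0\}$, and $\|e^{\tau\cL}|_{X_s}\|\lesssim e^{-\omega\tau}$ for some $\omega>0$.
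\end{lemma}
\begin{proof}
Write $\cL=\cL_0+\mathcal V$, where $\mathcal V\e=i(2|Q|^2\e+Q^2\bar\e)$. With $t=\frac12(1-e^{-2\tau})$,
\[
e^{\tau\cL_0}\e(y)=e^{-(1+i\nu)\tau}(e^{it\Delta}\e)(e^{-\tau}y),\qquad \|e^{\tau\cL_0}\|_{\dot H^1\to\dot H^1}=e^{-\tau/2}.
\]
By Lemma \ref{symbol} and Hardy's inequality, $\mathcal V$ is bounded on $\dot H^1$, and $\|\nabla\mathcal V\e\|_{L^2(r>R)}\lesssim R^{-2}\|\e\|_{\dot H^1}$. So $\cL$ is a generator. In the variables $(t,x)$ its flow is a linear Schr\"odinger flow whose potentials have bounded derivatives of all orders. Such a flow preserves Schwartz functions.

Let $\e_n\rightharpoonup0$ in $\dot H^1$. Then $e^{it\Delta}\e_n\to0$ in $L^2_{loc}$ for each $t$. By local smoothing \cite{CS}, the sequence is bounded in $L^2([0,\frac12];H^{3/2}_{loc})$. By interpolation it tends to zero in $L^2([0,\frac12];H^1_{loc})$. Therefore $\int_0^\tau\|\mathcal Ve^{\tau'\cL_0}\e_n\|_{\dot H^1}d\tau'\to0$, and
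\[
e^{\tau\cL}-e^{\tau\cL_0}=\int_0^\tau e^{(\tau-\tau')\cL}\,\mathcal V\,e^{\tau'\cL_0}\,d\tau'
\]
is compact. The essential growth bound of $e^{\tau\cL}$ is thus at most $-\frac12$. Any semigroup with negative essential growth bound has the stated splitting \cite[Section V.3]{EN}.
\end{proof}

Differentiating the symmetries shows that the functions \eqref{modes} are eigenfunctions with eigenvalues $0,1,2$. The projection onto a real spherical harmonic $\mathcal Y$ of degree $l$ commutes with the semigroup, so it preserves $X_u$. It therefore suffices to consider
\[
\e=Q(r)\,(f+ig)(r)\,\mathcal Y,\qquad z=(f,g)^\top\ \text{real}.
\]
For a function $X$ of $r$ put $\la X\ra=\int_0^\infty XM\,dr$, so that $\la r^{-2}X\ra=\int mX\,d\al$. By Hardy's inequality,
\[
\|\e\|_{\dot H^1}^2\sim_l\int\big(|\dot z|^2+|z|^2\big)d\al .
\]
We call the corresponding space of functions $z$ the energy space. Since $rQ'/Q=\zeta-1$, the linearized equation reads
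\begin{equation}\label{sys}
\pa_\tau z+U\dot z=J\cH z,\qquad \cH=A+r^{-2}W,\qquad A=-M^{-1}\pa_rM\pa_r,
\end{equation}
with $W=W_l:=\diag\big(l(l+1)-2M,\ l(l+1)\big)$. By \eqref{cont}, any two solutions satisfy
\begin{equation}\label{sympl}
(\pa_\tau-1)(M\,z\wedge\tilde z)=\pa_r\big[M(z\cdot\tilde z'-z'\cdot\tilde z-rU\,z\wedge\tilde z)\big].
\end{equation}

\section{A Lyapunov identity}\label{sec3}

We use the virial weight $rd$, and set
\[
d=0.3\,\eta^2,\qquad \tilde U=U+d,\qquad h=\frac{(Mrd)'}M=d(1-4s+2j),\qquad k=2(r\tilde U)'-1=1-4jU+2d(1-4s).
\]

\begin{lemma}\label{lyap}
Let $W(r)$ and $C(r)$ be real symmetric matrices, and put
\[
\cE(z)=\int m\big\{|\dot z|^2-r^2d\;z\wedge\dot z+(W+r^2C)z\cdot z\big\}d\al .
\]
Along smooth solutions of \eqref{sys} for which the boundary terms vanish, $\frac d{d\tau}\cE=-\cD$, where
\begin{equation}\label{D}
\begin{split}
\cD(z)={}&\int m\Big\{k|\dot z|^2+\dot h\,z\cdot\dot z+r^2Uh\;z\wedge\dot z+\big[(2\tilde U-1)W-\tilde U\dot W\big]z\cdot z\Big\}d\al\\
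&-\big\la(C+U\dot C)z\cdot z+2Cz\cdot J\cH z\big\ra .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Let $D=\pa_\tau+rU\pa_r$ and $\mathbf W=r^{-2}W$. By \eqref{cont}, $\frac d{d\tau}\la X\ra=\la DX+X\ra$. Also $Dz'=(Dz)'-(rU)'z'$, and $\cH$ is symmetric for $\la\cdot\ra$. Since $\cH z\cdot J\cH z=0$,
\[
\tfrac d{d\tau}\la|z'|^2+\mathbf Wz\cdot z\ra=\big\la(1-2(rU)')|z'|^2+(\mathbf W+U\dot{\mathbf W})z\cdot z\big\ra .
\]
Next, $rd+rU(rd)'-(rU)'rd=rUh$. Integrating by parts,
\begin{align*}
\tfrac d{d\tau}\la rd\;z\wedge z'\ra&=\big\la rUh\,z\wedge z'+\cH z\cdot(2rd\,z'+hz)\big\ra\\
&=\big\la rUh\,z\wedge z'+2(rd)'|z'|^2+h'z\cdot z'-d\,\dot{\mathbf W}z\cdot z\big\ra .
\end{align*}
Finally, $\frac d{d\tau}\la Cz\cdot z\ra$ is the last bracket in \eqref{D}. Combining the three identities gives the result.
\end{proof}

We apply the lemma to functions $z$ obtained from Schwartz solutions $\e$. They are regular at the origin, and both $z$ and $\pa_\tau z$ are symbols of order zero at infinity, so the boundary terms vanish. In each application $\cE$ and $\cD$ are bounded forms on the energy space. The time-integrated identity then extends to all solutions in $\dot H^1$ by density.

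\begin{lemma}\label{inertia}
Let $L$ act on a finite-dimensional real space, with spectrum in $\{\Re z\ge0\}$. Let $\cE,\cD$ be quadratic forms with $\frac d{d\tau}\cE=-\cD$ along $e^{\tau L}$. If $\cD$ is positive definite, then $\cE$ is negative definite.
\end{lemma}
\begin{proof}
Extend the forms to Hermitian ones. An eigenvector with eigenvalue $\lambda$ satisfies $2\Re\lambda\,\cE=-\cD\ne0$, so $\Re\lambda>0$. Hence $\cE(z)=-\int_{-\infty}^0\cD(e^{\tau L}z)\,d\tau$.
\end{proof}

We now collect the pointwise bounds needed for $l\ge1$. Define
\[
W_*=\omega_0I+\begin{pmatrix}\omega_1&\omega_2\\\omega_2&-\omega_1\end{pmatrix},\qquad
\begin{aligned}
\omega_0&=7.33+5.47\cos\al-0.33\cos2\al-0.44\cos3\al,\\
\omega_1&=0.58+0.13\cos\al-0.63\cos2\al-0.11\cos3\al,\\
\omega_2&=1.34-1.20\cos\al-0.25\cos2\al+0.12\cos3\al.
\end{aligned}
\]
Let $\Pi_1$ be the smallest eigenvalue of the symmetric matrix
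\[
(2\tilde U-1)W_*-\tilde U\dot W_*+s(2sU-1)I-\tfrac\eta4(JW_*-W_*J).
\]
Finally put
\begin{align*}
\Pi_2&=\min\big\{6(2\tilde U-1),\ (2\tilde U-1)(6-2M)+4\tilde UjM\big\},\\
\Gamma^2&=\dot h^2+\max\big\{(r^2Uh)^2,\ (r^2Uh+s\eta)^2\big\},\qquad \Gamma\ge0.
\end{align*}

\begin{lemma}\label{point}
We have $W_*+sI\ge0.75\,I$, and the following bounds hold:
\[
\begin{array}{c|cccccc}
&k\ge&\Gamma\le&\Pi_1\ge&\Pi_2\ge&\tilde U\le&|h|+\eta/2\le\\\hline
I_1&0.24&0.75&2.5&1.1&0.68&1.41\\
I_2&0.63&0.45&3&0.25&0.92&0.36\\
I_3&0.99&0.36&0.7&1.1&1.001&0.1
\end{array}
\]
\end{lemma}
\begin{proof}
Replace $(\zeta,m)$ by $(\zeta_*,m_0)$. By Proposition \ref{approx}, this changes $\Pi_2$ by less than $0.01$, the functions $k,\Gamma,\Pi_1$ by less than $0.003$, and $\tilde U,h$ by less than $10^{-4}$. What remains are inequalities between explicit cosine polynomials, which hold with more room than these errors. The values at multiples of $15^\circ$ are
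\[\footnotesize\setlength{\arraycolsep}{4pt}
\begin{array}{c|ccccccccccccc}
\al&0&15&30&45&60&75&90&105&120&135&150&165&180\\\hline
k&.27&.26&.25&.29&.42&.64&.89&1.08&1.15&1.13&1.07&1.02&1.00\\
\Gamma&0&.17&.51&.73&.65&.37&.21&.36&.41&.35&.20&.06&0\\
\Pi_1&3.2&3.0&2.9&3.3&4.6&6.5&7.7&7.3&5.6&3.4&1.7&.96&.80\\
\Pi_2&1.60&1.58&1.55&1.56&1.71&1.16&.45&.30&.62&1.12&1.57&1.85&1.94
\end{array}
\]
The relevant extrema between nodes are $k=0.25$ near $27^\circ$, $\Pi_1=2.85$ near $29^\circ$, $\Gamma=0.74$ near $49^\circ$, $\Gamma=0.41$ near $118^\circ$, and $\Pi_2=0.29$ near $102^\circ$. The smallest eigenvalue of $W_*+sI$ has its minimum $0.80$ at $\al=\pi$.
\end{proof}

\part{Application}

\section{High spherical classes}\label{sec4}

\begin{proposition}\label{high}
The space $X_u$ has no component in the classes $l\ge2$.
\end{proposition}
\begin{proof}
Take $W=W_l$ and $C=0$. Since $r^2d\le0.3$ and $W_l\ge6-2M>1$, we have $\cE\ge0$.

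By \eqref{ric} and $2\tilde U>1$, we have $(2\tilde U-1)W_l-\tilde U\dot W_l\ge\Pi_2I$. Completing the square in $\dot z$ gives
\[
\cD\ge\int m\Big(\Pi_2-\frac{\Gamma^2}{4k}\Big)|z|^2d\al .
\]
On $I_1,I_2,I_3$ the quotient $\Gamma^2/4k$ is at most $0.59$, $0.09$, $0.04$ respectively. So $\cD$ is positive definite. By Lemma \ref{inertia}, $\cE$ is negative definite on this component of $X_u$, which must therefore be $\{0\}$.
\end{proof}

\section{The first spherical class}\label{sec5}

\subsection{Double commutation}
For $l=1$, Galilean invariance and translation invariance give the matrix solution $\Phi e^{\tau\Lambda}$ of \eqref{sys}, where
\[
\Phi=\frac1r\begin{pmatrix}1-j&1-j\\\theta-r^2&\theta\end{pmatrix},\qquad \Lambda=\diag(-1,1),\qquad \det\Phi=1-j>0 .
\]
The second column corresponds to $-\pa_iQ$. The first grows like $r$ and is not in the energy space. We have
\[
\Xi:=\Phi'\Phi^{-1}=\frac1r\begin{pmatrix}1-\sigma_1&0\\-\sigma_2&1\end{pmatrix},\qquad
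\sigma_1=2+\frac{r j'}{1-j},\qquad \sigma_2=\frac{2\theta-\dot\theta}{1-j}.
\]
Put $N=\int_0^rM\det\Phi\,dr$, $b=N'/N$ and $B=rb$. Then $B(0)=5$, and
\begin{equation}\label{Beq}
b'/b=M'/M+\operatorname{tr}\Xi-b,\qquad\text{that is,}\qquad \dot B=B(3+2j-\sigma_1-B).
\end{equation}
For a given $z$, define
\[
\xi=\frac1N\int_0^rN'\,\Phi^{-1}z\,dr,\qquad \hat z=z-\Phi\xi,\qquad\text{so that}\quad\Phi\xi'=b\hat z .
\]

\begin{lemma}\label{darboux}
The map $z\mapsto\hat z$ is bounded on the energy space, and its kernel is spanned by the translation mode. If $z$ solves \eqref{sys} with $W=W_1$, then $\hat z$ solves \eqref{sys} with
\begin{equation}\label{What}
W=\widehat W:=\big(2+2B(B-2-2j)\big)I+\begin{pmatrix}3B\sigma_1-2M&B\sigma_2\\B\sigma_2&B\sigma_1\end{pmatrix}.
\end{equation}
\end{lemma}
\begin{proof}
Since $\Phi^\top J\Phi=\Phi J\Phi^\top=(\det\Phi)J$, we have $NJ\xi=\int_0^rM\Phi^\top Jz\,dr$. The columns of $\Phi$ are $O(r)$ and $O(r(1+r)^{-2})$, and $N\sim r^5(1+r)^{-4}$. Hence
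\[
|\Phi\xi|(r)\lesssim\frac{(1+r)^4}{r^4}\int_0^r\frac{t^3}{(1+t)^4}|z(t)|\,dt .
\]
Hardy's inequality gives $\int|\Phi\xi|^2d\al\lesssim\int|z|^2d\al$. Moreover $(\Phi\xi)'=\Xi\Phi\xi+b\hat z$ and $|\Xi|+b\lesssim r^{-1}$. This proves boundedness. If $\hat z=0$, then $\xi$ is constant, which identifies the kernel.

Write $\mathsf L=-rU\pa_r+J\cH$. Integrating \eqref{sympl} gives
\[
NJ\pa_\tau\xi=(1-\Lambda)NJ\xi+M\Phi^\top(z'-\Xi^\top z-rUJz).
\]
Apply this first to the solutions $\Phi e^{\tau\Lambda}\xi_0$. It shows that the right side equals $NJ\Lambda\xi$ when $(z,z')$ is replaced by $(\Phi\xi,\Phi'\xi)$. Subtracting, and multiplying by $-N^{-1}\Phi J$, we get
\[
\Phi(\pa_\tau-\Lambda)\xi=-bJ(\hat z'+b\hat z-\Xi^\top\hat z)-brU\hat z .
\]
On the other hand, the Leibniz rule gives
\[
\mathsf L(\Phi\xi)=\Phi\Lambda\xi-brU\hat z-J(\pa_r+\Xi+M'/M)(b\hat z).
\]
The terms in $\hat z'$ cancel in the difference. With \eqref{Beq} we obtain
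\[
\pa_\tau\hat z-\mathsf L\hat z=J\big[b^2-b'-bM'/M-b(\Xi+\Xi^\top)\big]\hat z
=J\big[-2b'-b(\Xi+\Xi^\top-\operatorname{tr}\Xi)\big]\hat z .
\]
Since $-2r^2b'=2B(B-2-2j+\sigma_1)$, this is \eqref{What}.
\end{proof}

\begin{lemma}\label{Wapprox}
In operator norm, $|\widehat W-W_*|\le\epsilon_1$, where $\epsilon_1=0.3$ on $I_1$ and $\epsilon_1=0.5$ on $I_2\cup I_3$.
\end{lemma}
\begin{proof}
Consider the cosine polynomials with the following coefficients, in units of $10^{-3}$:
\[\small
\begin{array}{c|rrrrrrrr}
n&0&1&2&3&4&5&6&7\\\hline
\tilde\sigma_1&1331&-1027&-337&38&5&-12&3&0\\
\tilde\sigma_2&952&-1168&173&78&-39&2&4&-2\\
\tilde B&2569&1959&422&39&9&2&0&0
\end{array}
\]
For the approximate profile, $\sigma_1+i\sigma_2$ equals $(2sZ-\dot Z)/\Re Z$. Summing the moduli of the coefficients, the real and imaginary parts of $(\tilde\sigma_1+i\tilde\sigma_2)\Re Z-2sZ+\dot Z$ are bounded by $0.0053$ and $0.0066$. In the same way,
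\[
\big|r\tilde B'-\tilde B(3+2j_*-\tilde\sigma_1-\tilde B)\big|\le0.007 .
\]
We have $\Re Z\ge2.4$ on $I_1$, $\Re Z\ge1.32$ for $r\le4$, and $\Re Z\ge1$ everywhere. The function $\tilde B$ decreases from $5$ to $1$, and $\tilde B\ge2.68$ on $I_1$.

Put $\varrho=r\tilde B'/\tilde B-(3+2j-\sigma_1-\tilde B)$. By \eqref{Beq},
\[
r(B-\tilde B)'=-B(B-\tilde B+\varrho)+(r\tilde B'/\tilde B)(B-\tilde B).
\]
As $B>0$ and $\tilde B'\le0$, this gives $|B-\tilde B|(r)\le\sup_{[0,r]}|\varrho|$. Together with Proposition \ref{approx}, we obtain
\[
\big(|\sigma_1-\tilde\sigma_1|,\ |\sigma_2-\tilde\sigma_2|,\ |B-\tilde B|\big)\le
\begin{cases}(0.004,\ 0.004,\ 0.007)&\text{on }I_1,\\(0.013,\ 0.016,\ 0.021)&\text{on }I_2\cup I_3.\end{cases}
\]
Substituting $(\tilde\sigma_1,\tilde\sigma_2,\tilde B,j_*,4sm_0)$ in \eqref{What} therefore changes $\widehat W$ by at most $0.16$ on $I_1$ and $0.36$ elsewhere. The resulting polynomial matrix is within $0.14$ of $W_*$.
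\end{proof}

\subsection{Positivity}

\begin{proposition}\label{first}
The component of $X_u$ in the class $l=1$ is spanned by $\pa_1Q,\pa_2Q,\pa_3Q$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lyap} to $\hat z$, with $W=\widehat W$ and $C=\frac\eta4I$. For Schwartz data, $\hat z$ is $O(r^3)$ at the origin and a symbol of order zero at infinity. Since $\widehat W+r^2C\ge0.25\,I$ and $r^2d\le0.3$, we have $\cE(\hat z)\ge0$.

After one integration by parts, the second line of \eqref{D} equals
\[
\int m\big\{s(2sU-1)|\hat z|^2+s\eta\;\hat z\wedge r\hat z'-\tfrac\eta2\,\hat z\cdot J\widehat W\hat z\big\}d\al .
\]
Write $\widehat W=W_*+E$. Since $(Mr\tilde U)'=M(1+h)$, another integration by parts gives
\[
\int m\big[(2\tilde U-1)E-\tilde U\dot E\big]\hat z\cdot\hat z\,d\al=\int m\big(2\tilde UE\hat z\cdot r\hat z'+hE\hat z\cdot\hat z\big)d\al .
\]
Completing the square in $r\hat z'$, we find
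\[
\cD(\hat z)\ge\int m\Big[\Pi_1-\big(|h|+\tfrac\eta2\big)\epsilon_1-\frac{(\Gamma+2\tilde U\epsilon_1)^2}{4k}\Big]|\hat z|^2d\al .
\]
By Lemma \ref{point}, the subtracted terms total at most $1.83$, $0.93$, $0.52$ on $I_1,I_2,I_3$, while $\Pi_1\ge2.5$, $3$, $0.7$ there. So $\cD(\hat z)$ is positive definite modulo the translation mode. Lemma \ref{inertia}, applied to the quotient, shows that the quotient is trivial.
\end{proof}

\section{The radial class}\label{sec6}

\subsection{The functional}
For $l=0$, the phase mode is $z=(0,1)^\top$, and the mode with eigenvalue $2$ is $z_T=(j,\nu-\theta)^\top$. Define the linearized energy
\[
\fe(z)=\frac2\pi\int m\big[r^2(\nu-\theta)f+\theta\dot g\big]d\al .
\]
It is bounded on the energy space. For Schwartz data it equals $\frac2\pi\la z\wedge z_T\ra$, by \eqref{cont}. Applying \eqref{sympl} with $\tilde z=e^{2\tau}z_T$ gives $\frac d{d\tau}\fe=-\fe$. Since $-1$ is not an eigenvalue of $\cL|_{X_u}$,
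\begin{equation}\label{constraint}
\fe=0\quad\text{on the radial part of }X_u .
\end{equation}

Expand $f=\sum_{n\ge1}f_n\phi_n$ and $g=\sum_{n\ge1}g_n\phi_n$ in the zonal harmonics $\phi_n=\sin n\al/\sin\al$ of $\mathbb S^3$. Put $F=f\sin\al$ and $G=g\sin\al$. Then
\begin{equation}\label{parseval}
\frac2\pi\int F^2d\al=\sum f_n^2,\qquad \frac2\pi\int\dot f^2d\al=\sum(n^2-1)f_n^2,\qquad \frac2\pi\int f^2d\al\le4\sum n^2f_n^2,
\end{equation}
the last being Hardy's inequality. We work modulo the phase mode and choose the representative with $g_1=0$. A norm on the quotient is $\|z\|^2=\sum n^2(f_n^2+g_n^2)$.

Take $W=W_0$ and $C=\diag\big(2Mr^{-2}s^3(4-3s),\,0\big)$ in Lemma \ref{lyap}. With $\chi=1+s+s^2-3s^3$, define
\begin{equation}\label{E0}
\cE_0(z)=\frac2\pi\int\big[m|\dot z|^2-0.3\,m\sin^2\!\al\;z\wedge\dot z-2m^2\chi F^2\big]d\al+0.6\,(f_1+f_2)^2 .
\end{equation}
The integral term is $\frac2\pi\cE(z)$.

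To differentiate $\cE_0$ we use \eqref{D} and the identity $\la(V+U\dot V)f^2\ra=-2\la UVf\dot f\ra$, with $V=2Mr^{-2}(1-4s^3+3s^4)$. Subtracting the time-dependent constant $g_1$ produces one extra term, $\fa\fb$. The result is $\frac d{d\tau}\cE_0=-\cD_0$, where
\begin{equation}\label{D0}
\begin{split}
\cD_0={}&\frac2\pi\int\Big[a|\dot z|^2-2c\dot f\dot g+\sin^2\!\al\,\big(w_0f^2+w_1f\dot f+w_2f\dot g+w_3g\dot f+w_4g\dot g\big)\Big]d\al\\
&+\fa(z)\fb(z)-1.2\,(f_1+f_2)\,\fp(z).
\end{split}
\end{equation}
The coefficients are
\begin{gather*}
a=mk,\qquad c=2m^2\eta s^3(4-3s),\qquad w_0=-1.2\,m^2\eta(1-j),\\
w_3=-0.3\,mU(1-4s+2j),\qquad w_4=m\dot h/\sin^2\al,\\
w_1=w_4-4m^2U\chi,\qquad w_2=-w_3-m^2s^2\big[24\eta^2-2(1-j)(4-3s)\big].
\end{gather*}
The linear forms, which are bounded after one integration by parts, are
\begin{gather*}
\fa=\pa_\tau g_1=\frac2\pi\int\sin^2\!\al\,\big(2Mr^{-2}f-Af-U\dot g\big)d\al,\qquad
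\fb=\frac2\pi\int0.3\,m\sin^2\!\al\,\dot f\,d\al,\\
\fp=\pa_\tau(f_1+f_2)=\frac2\pi\int\sin^2\!\al\,(1+2\cos\al)\big(Ag-U\dot f\big)d\al .
\end{gather*}
Here $A=-\eta^2\Delta_{\mathbb S^3}+2r^{-2}(\eta-j)\,r\pa_r$, and $-\Delta_{\mathbb S^3}\phi_n=(n^2-1)\phi_n$.

We study both $\cD_0$ and $\cE_0$ by a Schur complement argument.

\begin{lemma}\label{schur}
Let $\cQ$ be a quadratic form, $e$ a linear form, and $K>0$. Split $z=z_L+z_H$, where $z_L$ ranges over a finite-dimensional space and $z_H=\sum z_i\psi_i$. Suppose that $\cQ(z_H)\ge\sum\beta_iz_i^2$ with $\beta_i>0$, and that the form
\[
\mathsf S(z_L,\mu)=\cQ(z_L)+2\mu e(z_L)-\frac{\mu^2}K-\sum_i\frac{\big(\cQ(z_L,\psi_i)+\mu e(\psi_i)\big)^2}{\beta_i}
\]
is finite and has exactly $p+1$ negative eigenvalues. Then $\cQ+Ke^2\ge0$ on a subspace of codimension $p$.
\end{lemma}
\begin{proof}
For every $\mu\in\RR$ we have $Ke^2\ge2\mu e-\mu^2/K$. Minimizing in each $z_i$ gives $(\cQ+Ke^2)(z)\ge\max_\mu\mathsf S(z_L,\mu)$. The coefficient of $\mu^2$ in $\mathsf S$ is negative, so this maximum is a quadratic form in $z_L$ with $p$ negative eigenvalues.
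\end{proof}

\subsection{Positivity of the dissipation}

\begin{proposition}\label{Dpos}
If $\fe(z)=0$, then $\cD_0(z)\ge10^{-3}\|z\|^2$.
\end{proposition}
\begin{proof}
\underline{1. Replacement by explicit data.}
Let $\cD_*$ be the form \eqref{D0} with the coefficients replaced by the following cosine polynomials, in units of $10^{-3}$:
\[\footnotesize\setlength{\arraycolsep}{3.5pt}
\begin{array}{c|rrrrrrrrrrrr}
n&0&1&2&3&4&5&6&7&8&9&10&11\\\hline
a&824.1&154.5&-146.8&80.7&88.7&26.2&4.4&1.5&0.3&0&0&0\\
c&169.8&15.4&-221.0&-39.8&49.8&28.6&4.1&-3.0&-2.3&-1.0&-0.3&0\\
w_0&-1067&-1188&296&820&629&320&134&44&13&4&1&0\\
w_1&-9517&-13216&-4991&-1694&-526&-160&-46&-12&-3&-1&0&0\\
w_2&-293&-308&726&1023&357&-66&-140&-84&-35&-12&-4&-1\\
w_3&-45&-728&-294&-79&-13&-3&-1&0&0&0&0&0\\
w_4&-2183&-3849&-2479&-1106&-376&-105&-28&-7&-2&0&0&0
\end{array}
\]
The linear forms are replaced by the following ones, in the same units:
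\[\footnotesize\setlength{\arraycolsep}{4pt}
\begin{array}{c|rrrrrr|rrrrr}
&f_1&f_2&f_3&f_4&f_5&f_6&g_2&g_3&g_4&g_5&g_6\\\hline
\fa_*&1767&1282&753&442&71&13&979&-358&15&16&-4\\
\fb_*&0&-597&-414&-174&-51&-12&0&0&0&0&0\\
\fp_*&0&800&957&-421&31&14&1072&1050&-123&-341&-39\\
\fe_*&2185&417&589&-396&438&-427&-1420&169&-649&526&-560
\end{array}
\]
The first three vanish on the modes $n\ge7$. The form $\fe_*$ continues with the tail
\[
\sum_{n\ge7}(-1)^{n-1}(0.428f_n+0.553g_n).
\]

These numbers are the rounded expansions obtained from $(\zeta_*,m_0)$. Rounding and truncation cost at most $0.001$ for $a$ and for $c$, and at most $0.004$ for each $w_i$. Adding the errors from Proposition \ref{approx}, and writing $\triangle$ for the total change, we get
\[
|\triangle a|+|\triangle c|\le0.005,\qquad |\triangle w_0|\le0.005,\qquad |\triangle w_i|\sin\al\le0.008\quad(1\le i\le4).
\]
By \eqref{parseval}, the first line of \eqref{D0} changes by at most $0.013\|z\|^2$. Likewise $|\triangle\fa|,|\triangle\fp|\le0.002\|z\|$ and $|\triangle\fb|\le0.001\|z\|$. The forms $\fa_*$, $\fb$ and $f_1+f_2$ have norms at most $2$, $0.34$ and $1.12$. So the second line changes by at most $0.006\|z\|^2$.

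Proposition \ref{approx} bounds the errors in the two weights $mr^2(\nu-\theta)$ and $m\theta$ by $0.007$ and $0.0013$. By \eqref{parseval}, and including rounding, $|\triangle\fe|\le0.021\|z\|$. Hence $20\fe_*^2\le0.009\|z\|^2$ when $\fe(z)=0$. It remains to prove that
\begin{equation}\label{goal}
\cQ+20\fe_*^2\ge0,\qquad \cQ:=\cD_*-0.03\|\cdot\|^2 .
\end{equation}

\underline{2. High modes.}
From now on $a,c,w_i$ denote the tabulated polynomials. Put
\[
b_f=w_0-\tfrac12(3w_1\cos\al+\dot w_1),\qquad b_g=-\tfrac12(3w_4\cos\al+\dot w_4).
\]
After integration by parts, the integrand of $\cD_*$ is
\[
a|\dot z|^2-2c\dot f\dot g+b_fF^2+b_gG^2+\sin\al\,(w_2F\dot g+w_3G\dot f).
\]
One has $b_f\ge-5.4$ and $b_g\ge-1.5$; the minima are $-5.33$ near $86^\circ$ and $-1.41$ near $65^\circ$. The functions
\[
a_1=a-0.45-\frac{w_3^2\sin^2\al}{4(b_g+3)},\qquad a_2=a-0.45-\frac{w_2^2\sin^2\al}{4(b_f+10)}
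\]
satisfy $a_1,a_2\ge0.05$ and $c^2\le0.93\,a_1a_2$. The ratio $c^2/(a_1a_2)$ takes the values
\[\small
\begin{array}{c|cccccccccc}
\al\ (\text{degrees})&45&60&63.75&67.5&71.25&75&90&105&120&150\\\hline
c^2/(a_1a_2)&.19&.80&.89&.92&.88&.81&.53&.37&.26&.08
\end{array}
\]
and has its maximum near $67^\circ$. Completing squares, the integrand is at least $0.45|\dot z|^2-10F^2-3G^2$. For $z_H$ supported on $n\ge7$ we conclude that
\[
\cQ(z_H)\ge\sum_{n\ge7}\big[(0.42n^2-10.5)f_n^2+(0.42n^2-3.5)g_n^2\big].
\]

\underline{3. Low modes.}
We apply Lemma \ref{schur} with these weights, $e=\fe_*$ and $K=20$. The entries of $\cQ$ follow from the tables by the rules
\begin{gather*}
\dot\phi_n=\tfrac{n-1}2\phi_{n+1}-\tfrac{n+1}2\phi_{n-1},\qquad
\int w\dot f\dot g\,d\al=\int\big[wF_\al G_\al+(w_\al\cot\al-w)FG\big]d\al,\\
\frac2\pi\int w\sin n\al\,\sin n'\al\,d\al=\tfrac12\big[(1+\delta_{nn'})w^{(|n-n'|)}-w^{(n+n')}\big],
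\end{gather*}
where $w^{(n)}$ is the $n$-th cosine coefficient of $w$. The matrix of $\cQ$ is banded. So the only infinite sum in $\mathsf S$ occurs in the coefficient of $\mu^2$, and it equals
\[
\sum_{n\ge7}\Big(\frac{0.428^2}{0.42n^2-10.5}+\frac{0.553^2}{0.42n^2-3.5}\Big)=0.208\ldots
\]
Order the variables as $(f_1,f_2,f_3,\mu,f_4,f_5,f_6,g_2,\dots,g_6)$. To within $0.01$ in each entry, the lower triangle of $\mathsf S$ is
\[\footnotesize\setlength{\arraycolsep}{3pt}
\begin{pmatrix}
-1.25\\
2.68&4.88\\
4.22&5.37&10.58\\
2.18&.41&.54&-.26\\
2.87&5.49&6.18&-.55&14.73\\
1.18&3.26&4.67&.23&5.42&19.55\\
.28&1.11&1.79&-.74&.35&2.81&19.31\\
-.10&-1.27&-.56&-1.43&.68&.28&.02&3.80\\
.31&.14&-1.13&.13&-.56&1.11&.47&1.68&7.95\\
.01&1.34&.72&-.73&-2.72&-1.76&.90&1.05&2.07&13.12\\
-.70&-.31&1.30&.47&-.56&-5.33&-5.33&1.60&.67&2.45&18.94\\
-.46&-.97&.29&-.62&2.92&-.96&-5.27&.97&1.57&-.39&3.95&25.77
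\end{pmatrix}.
\]
Symmetric Gaussian elimination, starting from the last variable, gives the pivots
\[
25.8,\quad18.3,\quad12.8,\quad7.5,\quad3.3,\quad16.9,\quad17.5,\quad12.2,\quad-1.0,\quad6.6,\quad0.7,\quad0.4 .
\]
The moduli of the entries of the inverse matrix sum to less than $100$, so errors of $0.01$ in the entries cannot change the signature. Thus $\mathsf S$ has exactly one negative eigenvalue, and Lemma \ref{schur} gives \eqref{goal}.
\end{proof}

\begin{remark}\label{check}
The exact mode $z_T$ tests both the algebra and the tables. It must satisfy $\fe=0$, $\fp=2(f_1+f_2)$ and $\cD_0=-4\cE_0$. The tables give $|\fe_*(z_T)|<10^{-3}$, $\fp_*(z_T)=0.646$ with $f_1+f_2=0.323$, and $\cD_*(z_T)=1.235$. A separate quadrature of \eqref{E0} gives $\cE_0(z_T)=-0.309$.
\end{remark}

\subsection{Index of the functional}

\begin{proposition}\label{index}
On $\ker\fe$, the form $\cE_0$ has negative index at most one.
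\end{proposition}
\begin{proof}
We discard the last term of \eqref{E0}. Since $g_1=0$ and $m\ge0.507$, we have $1.52\int G^2\le\int m\dot g^2$. Also $m\sin^2\al\le1.55$. By Cauchy--Schwarz,
\[
0.3\,\Big|\int m\sin\al\,(F\dot g-G\dot f)\Big|\le0.1\int mF^2+0.09\int m\dot f^2+0.48\int m\dot g^2 .
\]
Let $e=\frac2\pi\int mr^2(\nu-\theta)f\,d\al$. Since $\int m\theta^2d\al\le1.32$, the constraint $\fe=0$ gives
\[
\frac2\pi\int m\dot g^2d\al\ge\frac\pi{2.64}\,e^2 .
\]

Write $\tilde F=\sqrt{m_*}\,F=\sum\tilde f_n\sin n\al$ and $\varphi=\sqrt{m_*}\,\sin\al$. Then $\int m_*\dot f^2=\int\big(\tilde F_\al^2+\varphi^{-1}\varphi_{\al\al}\tilde F^2\big)$. Using $|\log(m/m_*)|\le0.0012$, we obtain
\[
\frac{\cE_0}{0.908}\ge\sum n^2\tilde f_n^2-\frac2\pi\int\Big[-\frac{\varphi_{\al\al}}\varphi+\frac{10}9(2m_*\chi+0.1)\Big]\tilde F^2d\al+0.68\,e^2 .
\]
The bracket has cosine coefficients $5.083,\ 5.678,\ 0.835,\ 0.096,\ 0.038,\ 0.027$, with a remainder below $0.01$. It is therefore at most
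\[
\Omega=5.2+5.68\cos\al+0.84\cos2\al+0.1\cos3\al\le11.82 .
\]
Next, the expansion of $\sqrt{m_*}\,r^2(\nu-\theta_*)$ begins $0.971,\ -0.124,\ -0.686,\ -0.174,\ 0.017,\ -0.003,\ -0.003$. With Proposition \ref{approx} and \eqref{parseval}, this gives
\[
|e-e_*|\le0.04\Big(\sum n^2\tilde f_n^2\Big)^{1/2},\qquad e_*=1.94\tilde f_1-0.25\tilde f_2+0.6\sum_{n\ge3}(-1)^{n-1}\tilde f_n .
\]
Hence $\cE_0/0.908\ge\cQ+0.6e_*^2$, where now $\cQ=0.99\sum n^2\tilde f_n^2-\frac2\pi\int\Omega\tilde F^2d\al$.

Apply Lemma \ref{schur} with high modes $n\ge5$ and $\beta_n=0.99n^2-11.82$. In the variables $(\tilde f_1,\tilde f_2,\mu,\tilde f_3,\tilde f_4)$, and to within $0.01$, the lower triangle of $\mathsf S$ is
\[\small
\begin{pmatrix}
-3.79\\-2.79&-1.24\\1.94&-.25&-1.77\\-.42&-2.84&.62&3.70\\-.05&-.43&-.48&-2.93&10.01
\end{pmatrix}.
\]
Starting from the last variable, the pivots are $10.0,\ 2.8,\ -1.9,\ -4.3,\ 0.4$. Again the moduli of the entries of the inverse sum to less than $100$. So $\mathsf S$ has exactly two negative eigenvalues, and $\cE_0\ge0$ on a subspace of codimension at most one in $\ker\fe$.
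\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\mathcal X$ be the radial part of $X_u$ modulo $iQ$. By \eqref{constraint} and Proposition \ref{Dpos}, $\cD_0$ is positive definite on $\mathcal X$. By Lemma \ref{inertia}, $\cE_0$ is negative definite there. Proposition \ref{index} gives $\dim\mathcal X\le1$, so $\mathcal X$ is spanned by $z_T$. With Propositions \ref{high} and \ref{first}, $X_u$ is the span of \eqref{modes}. Lemma \ref{split} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
\underline{1. The time-one map.}
On a time interval $I$, use the norm $\|u\|_{S}=\|\nabla u\|_{L^\infty L^2\cap L^4L^3}$. H\"older's inequality and $\dot H^1\subset L^6$ give
\[
\|\nabla(u_1\bar u_2u_3)\|_{L^{4/3}L^{3/2}}\lesssim|I|^{1/2}\prod_{i=1}^3\|u_i\|_S .
\]
By the Strichartz estimates \cite{Ca} and the implicit function theorem, \eqref{NLS} is locally well posed in $\dot H^1$, with smooth dependence on the data. Consequently the flow of \eqref{renorm} is defined near $Q$ for $0\le\tau\le1$, and is Lipschitz there uniformly in $\tau$. Its time-one map has the form
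\[
Q+\e\mapsto Q+L\e+\mathcal N(\e),\qquad L=e^{\cL},
\]
where $\mathcal N$ is smooth, $\mathcal N(0)=0$ and $D\mathcal N(0)=0$.

\underline{2. The stable manifold.}
Let $P_u,P_s$ be the projections of Lemma \ref{split}. By Theorem \ref{thm1}, $\|L^{-n}P_u\|\lesssim1$ and $\|L^nP_s\|\lesssim e^{-\omega n}$ for $n\ge0$. For small $\psi\in X_s$, the system
\[
\e_n=L^n\psi+\sum_{0\le i<n}L^{n-1-i}P_s\mathcal N(\e_i)-\sum_{i\ge n}L^{n-1-i}P_u\mathcal N(\e_i)
\]
is a contraction for the norm $\sup_ne^{\omega n}\|\e_n\|_{\dot H^1}$. This gives a Lipschitz map $H$ from a ball of $X_s$ to $X_u$, with $\|H(\psi)\|\lesssim\|\psi\|^2$. The solution of \eqref{renorm} with data $Q+\psi+H(\psi)$ exists for all $\tau\ge0$ and satisfies
\[
\|v(\tau)-Q\|_{\dot H^1}\lesssim e^{-\omega\tau}\|\psi\|_{\dot H^1}.
\]

\underline{3. Choice of parameters.}
For $p=(\sigma,x_0,\gamma_0)\in\RR^5$, put
\[
\e^p=e^{-i\gamma_0}e^{(1+i\nu)\sigma}u_0(x_0+e^\sigma\,\cdot)-Q .
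\]
This is continuous in $p$ with values in $\dot H^1$. By Lemma \ref{symbol},
\[
\e^p=\mathcal Tp+O_{\dot H^1}(|p|^2+\epsilon),\qquad \mathcal Tp=\sigma(1+i\nu+y\cdot\nabla)Q+x_0\cdot\nabla Q-i\gamma_0Q .
\]
By Theorem \ref{thm1}, $\mathcal T:\RR^5\to X_u$ is an isomorphism. For a large constant $C$ and small $\epsilon$, the continuous map
\[
p\mapsto p-\mathcal T^{-1}\big(P_u\e^p-H(P_s\e^p)\big)
\]
sends the ball $|p|\le C\epsilon$ into itself. Brouwer's theorem gives $p$ with $P_u\e^p=H(P_s\e^p)$.

Apply Step 2 with initial time $\tau=-\sigma$, and return to the variables $(t,x)$. This proves the decomposition, with $T=\frac12e^{2\sigma}$. The limit of $(2(T-t))^{1/4}\|\nabla u\|_{L^2}$ follows by scaling.

\underline{4. Finite mass.}
The inclusion $H^1\subset\dot H^1$ is continuous and dense, so the data of finite mass form a nonempty open subset of $H^1$. For them, $\||u|^2u\|_{L^2}\lesssim\|\nabla u\|_{L^2}^3\lesssim(T-t)^{-3/4}$ is integrable on $[0,T)$. By Duhamel's formula, $u(t)$ converges in $L^2$.
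\end{proof}

\appendix
\section{Approximation of the profile}\label{appA}

\begin{proof}[Proof of Proposition \ref{approx}]
\underline{1. The residual.}
Substituting $(\zeta_*,M_*)$ in the first equation of \eqref{ric} leaves the residual $sR$, where
\[
R=R_0+4(m_*-m_0),\qquad R_0=-\dot Z-(2+\cos\al)Z+sZ^2+4i(1+i\nu-sY)+4m_0 .
\]
In units of $10^{-6}$, and to within one unit, the cosine coefficients of $R_0$ are
\[\small
\begin{array}{c|rrrrrrrrrrrrrrr}
n&0&1&2&3&4&5&6&7&8&9&10&11&12&13&14\\\hline
\Re&1&3&3&2&1&0&1&0&0&-3&0&-1&6&1&-2\\
\Im&2&-3&0&2&-2&2&0&1&3&1&-3&0&1&-4&0
\end{array}
\]
and the later ones total less than two units. Summing the moduli of the unrounded coefficients gives $|R_0|\le5\cdot10^{-5}$ and $|\dot R_0|\le4\cdot10^{-4}$.

In the same way, $R_1=m_0-Q(0)^2+\int_0^sm_0\Re Y\,ds$ satisfies $|R_1|\le5\cdot10^{-6}$ and $|\dot R_1|\le5\cdot10^{-5}$. Now
\[
(m_0-m_*)+\int_0^s(m_0-m_*)\Re Y\,ds=R_1,\qquad \Re Y>0,
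\]
so $|m_0-m_*|\le2\sup|R_1|\le10^{-5}$. We conclude that
\[
|R|\le10^{-4},\qquad |r(sR)'|\le10^{-3}.
\]
We shall also use that $-0.08\le j_*\le1$, that $0<U_*\le0.875$ for $r\le4$, and that
\[
|j_*|\le0.06,\qquad U_*\ge0.873,\qquad 2.03\le M_*\le2.17,\qquad |2\zeta_*-1-\dot\zeta_*|\le2.5\qquad(r\ge4).
\]
Put $\delta=\zeta-\zeta_*$ and $\ell=\log(M/M_*)$. Both are $O(r^2)$ at the origin, and
\begin{equation}\label{err}
\dot\delta+(\zeta+\zeta_*-1+ir^2)\delta=-\Sigma,\qquad \Sigma=sR+M_*(e^\ell-1),\qquad \dot\ell=2\Re\delta .
\end{equation}

\underline{2. The region $r\le4$.}
Let $\rho^2=|\delta|^2+M_*(e^\ell-1-\ell)$. The cross terms cancel in its derivative:
\[
\rho\dot\rho=(1-j-j_*)|\delta|^2+j_*M_*(e^\ell-1-\ell)-s\,\Re(\bar\delta R).
\]
As long as $|\delta|\le0.01$, this gives $\dot\rho\le1.2\rho+r^2/40000$, and hence $\rho\le r^2/32000$. By continuity the bound holds up to $r=4$. Integrating $\dot\ell=2\Re\delta$ gives the bound on $\ell$. Finally, \eqref{err} gives
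\[
|\dot\delta|\le(3.6+0.88r^2)\frac{r^2}{32000}+\frac{r^2}{40000}\le\frac{r^2(5+r^2)}{36000}.
\]

\underline{3. The modulus for $r\ge4$.}
Suppose that $|\ell|\le0.0012$ on $[4,r_1]$. Then $|\Sigma|\le S:=0.00271$ there. By \eqref{err}, the function $w=|\delta|\sqrt{MM_*}/r$ satisfies
\begin{equation}\label{wr}
|w'|\le S\sqrt{MM_*}/r^2,\qquad 2.02\le\sqrt{MM_*}\le2.18 .
\end{equation}
Integrating from $r=4$ gives $|\delta|\le1.08\,(0.0005+S)\,r/4$. Hence $|U-U_*|\le0.00174/r$ and $U\ge0.87$.

The identity $r(\log MU)'=1/U-1$ holds for the profile, by \eqref{cont}. For the approximate profile it holds up to the term $2s\Im R/(r^2U_*)$, whose integral over $r\ge4$ against $dr/r$ is less than $10^{-5}$. Subtracting and integrating from $4$,
\[
|\ell|\le0.0005+0.00008+10^{-5}+\frac{0.00174}{4\cdot0.87^2}<0.0012 .
\]
By continuity, $|\ell|\le0.0012$ for all $r\ge4$.

\underline{4. The derivatives for $r\ge4$.}
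By Lemma \ref{symbol}, $\delta$ and $\dot\delta$ are bounded, so $w\to0$ at infinity. Integrating \eqref{wr} from infinity gives $|\delta|\le1.08S\le0.003$.

Let $D_0$ and $D_1$ be the suprema of $|\delta|$ and $|\dot\delta|$ on $r\ge4$. The coefficient of $\delta$ in \eqref{err} has imaginary part at least $0.87r^2$. Therefore
\begin{equation}\label{D0D1}
0.87\,r^2|\delta|\le D_1+S,\qquad D_0\le(D_1+S)/13.9 .
\end{equation}
Differentiating \eqref{err}, and using it to eliminate $ir^2\delta$, we obtain
\[
\ddot\delta+(2\zeta-3+ir^2)\dot\delta=2(\zeta+\zeta_*-1-\dot\zeta_*)\delta+2\Sigma-\dot\Sigma,
\]
where $\dot\Sigma=2M\Re\delta+2j_*(M-M_*)+r(sR)'$. The right side is bounded by $10D_0+0.007$, and $\Re(2\zeta-3)\le-2.99$ because $j_*\le0$ for $r\ge4$. Integration from infinity gives $2.99D_1\le10D_0+0.007$. With \eqref{D0D1}, this yields $D_1\le0.004$ and $r^2|\delta|\le0.008$.
\end{proof}

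\end{document}
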